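\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Irreducible polynomials in characteristic two with two thirds of the coefficients prescribed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count irreducible polynomials of degree $n$ with prescribed coefficients over any fixed finite field of characteristic two, including $\F_2$. We obtain an asymptotic formula with a power saving when up to $(2/3-\epsilon)n$ leading and trailing coefficients are prescribed. The Riemann Hypothesis gives $(1/2-\epsilon)n$. The same formula holds for up to $(1/2-\epsilon)n$ coefficients forming a bounded number of progressions of difference $1$ or $2$, placed anywhere, and here $1/2$ is best possible. The main step is a power saving for the M\"obius function in very short progressions, which we prove by a dimension count.
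\end{abstract}

\section{Introduction and Statement of Result}

How many coefficients of an irreducible polynomial over $\F_q$ can be chosen in advance? Fix $\mathcal I\subset\{0,\ldots,n-1\}$ and $c_i\in\F_q$ for $i\in\mathcal I$. Let $\sS$ be the set of monic polynomials of degree $n$ whose $T^i$-coefficient is $c_i$ for all $i\in\mathcal I$, and let $\pi(\sS)$ be the number of its irreducible members. One expects $\pi(\sS)$ to be close to $\mathfrak S q^{n-|\mathcal I|}/n$, where
\[
\mathfrak S=\begin{cases}1&0\notin\mathcal I,\\ q/(q-1)&0\in\mathcal I,\ c_0\ne0,\\ 0&0\in\mathcal I,\ c_0=0.\end{cases}
\]

The existence problem for $|\mathcal I|=1$ was posed by Hansen and Mullen \cite{HM} and solved by Wan \cite{Wan} and Ham and Mullen \cite{HamM}. For arbitrary $\mathcal I$, Pollack \cite{Pol} reached $(1-\epsilon)\sqrt n$ coefficients. Ha \cite{Ha}, adapting a method of Bourgain \cite{Bou}, reached $(1/4-\epsilon)n$ for large $q$ and $n/10$ for every $q$.

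More is known when the prescribed positions form blocks. For one block of zeros in any location, Garefalakis \cite{Gar} obtained about $n/3$. For leading and trailing coefficients, Weil's Riemann Hypothesis gives $(1/2-\epsilon)n$; see Hayes \cite{Hay} and Hsu \cite{Hsu}. This is the square-root barrier for primes in short intervals and arithmetic progressions. Sawin \cite{Saw1,Saw2} and Sawin and Shusterman \cite{SS} have passed that barrier using $\ell$-adic cohomology. The Betti numbers in their estimates force $q$ to be large, so binary polynomials are outside the scope of those results.

We pass the barrier over every field of characteristic two. \emph{Throughout, $q$ is a fixed power of $2$.}

\begin{thm}\label{thm:main}
Let $\epsilon>0$, $K\ge1$ and $n\ge2$. Suppose that one of the following holds.
\begin{enumerate}
\item[(i)] $\mathcal I=\{0,\ldots,k-1\}\cup\{n-\ell,\ldots,n-1\}$ with $k,\ell\ge0$ and $k+\ell\le(2/3-\epsilon)n$.
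\item[(ii)] $\mathcal I$ is a union of at most $K$ arithmetic progressions of difference $1$ or $2$, and $|\mathcal I|\le(1/2-\epsilon)n$.
\end{enumerate}
Then
\[
\pi(\sS)=\frac{\mathfrak S q^{n-|\mathcal I|}}{n}\left(1+O(q^{-\delta n})\right),
\]
where $\delta>0$ and the implied constant depend only on $q$, $\epsilon$ and $K$.
\end{thm}

Part (i) contains the analogue of the prime number theorem in all intervals $[x,x+x^{1/3+\epsilon}]$. The constant $1/2$ in (ii) cannot be raised: for even $n$, setting the $n/2$ coefficients of odd index equal to zero leaves only squares.

\begin{cor}\label{cor:main}
Let $\epsilon>0$, and let $n$ and $k$ be large.
\begin{enumerate}
\item For every monic $f$ of degree $n$ there is an irreducible $\varpi$ with $\deg(\varpi-f)\le(1/3+\epsilon)n$.
\item Every invertible class modulo $T^k$ contains an irreducible of degree at most $(3/2+\epsilon)k$.
\item There is an irreducible polynomial of degree $n$ over $\F_2$ with at most $(1/6+\epsilon)n$ nonzero coefficients.
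\end{enumerate}
\end{cor}

The Riemann Hypothesis gives these statements with the constants $1/2$, $2$ and $1/4$. For the last one, which holds even for primitive polynomials, see Shparlinski \cite{Shp}.

Part (ii) of Theorem \ref{thm:main} comes from a more general result.

\begin{thm}\label{thm:gap}
Let $a_0$ be monic of degree $n$. For $1\le i\le K$ let $a_i$ be a nonzero polynomial and $h_i\ge\epsilon n$ an integer with $\deg a_i+2h_i-2<n$. Put
\[
\sS=\{a_0+a_1x_1^2+\cdots+a_Kx_K^2:\deg x_i<h_i\},\qquad g=\gcd(a_1,\ldots,a_K).
\]
If $(a_0,g)=1$ and $|\sS|\ge q^{(1/2+\epsilon)n}$, then
\[
\pi(\sS)=\frac{|g|}{\phi(g)}\cdot\frac{|\sS|}{n}\left(1+O(q^{-\delta n})\right),
\]
where $\delta>0$ and the implied constant depend only on $q$, $\epsilon$ and $K$.
\end{thm}

Every polynomial is uniquely of the form $x_1^2+Tx_2^2$. The theorem therefore covers generalized arithmetic progressions $a_0+\sum a_ix_i$ of any bounded rank, down to the size that the Riemann Hypothesis reaches in rank one. Rank two gives the following, where $\|\cdot\|$ is the norm of the fractional part.

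\begin{cor}\label{cor:alpha}
Let $\epsilon>0$ and $\alpha,\beta\in\F_q((1/T))$ with $\alpha\notin\F_q(T)$. Then $\|\alpha\varpi+\beta\|<|\varpi|^{-1/2+\epsilon}$ for infinitely many monic irreducible $\varpi$.
\end{cor}

For rational primes and $\beta=0$, Matom\"aki \cite{Mat} obtained the exponent $1/3$. For function fields see Baier and Molla \cite{BM}, and the recent preprint of Molla \cite{Mol} on exponents beyond $1/3$.

All of these results rest on the next estimate.

\begin{thm}\label{thm:mu}
Let $a_0$ be monic of degree at most $n$ and let $h\ge\epsilon n$ be an integer. Suppose that $a_1a_2$ is not a square and that $\deg a_i+2h-2<\deg a_0$ for $i=1,2$. Then
\[
\sum_{\deg x_1,\,\deg x_2<h}\mu(a_0+a_1x_1^2+a_2x_2^2)\ll q^{2h-\delta n},
\]
where $\delta>0$ and the implied constant depend only on $q$ and $\epsilon$.
\end{thm}

The proof has three steps. First, along a family $f+as^8$ we write $\mu$ as an additive character of a sum of residues. Second, we choose the direction $a$ so that the residues at one auxiliary prime form a polynomial of large degree in the coordinates of $s$. Third, we show that the other residues, which are of Kloosterman type, cannot cancel this polynomial. For this we bound the dimension of the space of functions on each level set of the phase, using a filtration in which division by a linear function has bounded degree.

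Several ingredients have a history. We study $\mu$ through $2$-adic lifts, as did Swan \cite{Swan} and, for inseparable families, Conrad, Conrad and Gross \cite{CCG}. Restricting $\mu$ to cosets of $p$-th powers and then deducing results on primes is the strategy of Sawin and Shusterman \cite{SS} in odd characteristic. They bound short sums of Kloosterman type for large $q$ in \cite{SS2}. Bounding a set by the dimension of its space of functions is the method of Smolensky \cite{Smo}, and low-degree relations for inversion in a binary field appear in \cite{NGG}. Finally, Theorem \ref{thm:main}(i) comes from covering a hyperbola by tangent lines, as in Vorono\"{\i}'s work on the divisor problem \cite{Vor}.

Our method does not treat odd $q$, nor arbitrarily scattered sets $\mathcal I$ as in \cite{Ha}. The saving $\delta$ is effective but very small.

\subsection{Notation}

We put $|f|=q^{\deg f}$. The letters $m,b$ denote monic polynomials, and $\varpi,\Pi$ denote monic irreducibles, also called primes. The functions $\mu$, $\phi$, $\Lambda$ are those of M\"obius, Euler and von Mangoldt, so that
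\begin{equation}\label{eq:Lambda}
\Lambda(f)=-\sum_{mb=f}\mu(m)\deg m .
\end{equation}
A nonzero polynomial of degree at most $n$ has $q^{o(n)}$ monic divisors. We always assume that $n$ is large and $\epsilon$ is small. The value of $\delta>0$ may change from line to line.

For a rational function $\rho$, we write $\rho'$ and $\rho^{[2]}$ for the coefficients of $z$ and $z^2$ in $\rho(T+z)$. The squares in $\F_q(T)$ form the field $\F_q(T^2)$, and every derivative is a square.

Let $\kk$ be an algebraic closure of $\F_q$, and let $\mathcal A$ be a finite $\F_2$-vector space. A function $\mathcal A\to\kk$ is \emph{linear} if it is additive. It has \emph{degree at most $d$} if it is a $\kk$-linear combination of products of at most $d$ linear functions. The square of a linear function is linear, so squaring does not raise the degree. Similarly, let $v\mapsto f_v$ be an $\F_2$-affine map from $\mathcal A$ to $\F_q[T]$, and let $\rho\in\F_q(T)$ and $\theta\in\kk\cup\{\infty\}$. Then
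\begin{equation}\label{eq:binary}
v\mapsto\Res_\theta(\rho f_v^e\,dT)\ \text{ has degree at most the binary digit sum of }e .
\end{equation}

For squarefree $L$, let $H(L)$ be the set of ring homomorphisms $\F_q[T]\to\kk$ that vanish at $L$. They need not be $\F_q$-linear. There are $\log_2|L|$ of them, and squaring permutes each $H(\varpi)$ cyclically.

\section{Preliminaries}

\begin{lem}\label{lem:mainterm}
If $g\ne0$, $\deg g\le n$ and $n/3\le h\le n$, then
\[
-\sum_{\deg m\le h,\ (m,g)=1}\frac{\mu(m)\deg m}{|m|}=\frac{|g|}{\phi(g)}+O(q^{-n/7}).
\]
\end{lem}
\begin{proof}
We have
\[
\sum_{(m,g)=1}\frac{\mu(m)z^{\deg m}}{|m|}=(1-z)\prod_{\varpi\mid g}\left(1-\frac{z^{\deg\varpi}}{|\varpi|}\right)^{-1}.
\]
The derivative at $z=1$ is $-|g|/\phi(g)$. The right side is holomorphic for $|z|\le q^{1/2}$, and is at most $q^{o(n)}$ there by the divisor bound. Cauchy's estimate bounds the tail.
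\end{proof}

\begin{lem}\label{lem:indep}
Any $t$ or fewer distinct ring homomorphisms $\F_q[T]\to\kk$ are linearly independent over $\kk$ as functions on $\{v:\deg v<t\}$.
\end{lem}
\begin{proof}
Evaluate a linear relation at $cT^i$ for $c\in\F_q$ and $i<t$. The embeddings of $\F_q$ in $\kk$ are linearly independent, so the relation splits according to the restriction to $\F_q$. Each part is a Vandermonde system with distinct nodes.
\end{proof}

\subsection{Analysis on $\mu(f+as^8)$}

Let $f$ be monic and let $a\ne0$ be coprime to $f$, with $\deg a<\deg f\le n$. Put
\begin{equation}\label{eq:w}
\rho=f/a,\qquad w^2=f'a-fa',\qquad g=f+as^8 .
\end{equation}
Since $g'a-ga'=w^2$ and $(g,a)=1$, the polynomial $g$ is squarefree if and only if $(g,w)=1$.

\begin{lem}\label{lem:formula}
Suppose that $f$ is squarefree. There are $R,x\in\F_q(T)$, independent of $s$, with the following properties.
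\begin{enumerate}
\item[(a)] $w^2x$ is a polynomial, and $w^8R$ is a polynomial of degree at most $8n$.
\item[(b)] $x'=\rho^{[2]}/\rho'+w'/w+a'/a$ and $R'=x'+xx'+x'^2\rho/\rho'$.
\item[(c)] If $\deg(as^8)<\deg f$ and $g$ is squarefree, then $\mu(g)=\mu(f)(-1)^\Phi$, where
\[
\Phi=\Tr_{\F_q/\F_2}\sum_\theta\Res_\theta\frac{Rw^2s^8}{fg}\,dT
\]
and $\theta$ runs over $\infty$ and the distinct roots of $w$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal O$ be the unramified extension of $\Z_2$ with residue field $\F_q$. Lift $f,a,s,w$ to $F,A,S,W\in\mathcal O[T]$ of the same degrees, with $F$ monic. Put $G=F+AS^8$ and $\Psi=F/A$. Define $X$ by
\[
F'A-FA'=W^2(1+2X),
\]
so that $W^2X\in\mathcal O[T]$ has degree at most $2n$. Let $x$ be the reduction of $X$ modulo $2$. The logarithmic derivative of $\Psi'=(W/A)^2(1+2X)$, divided by $2$, gives the first formula in (b).

The ring $\mathcal R=\mathcal O[T]/(G)$ is a product of unramified extensions of $\Z_2$, and $A,W$ are units in it. Write $\mathrm N$ and $\Tr$ for its norm and trace to $\Z_2$. The theorem of Stickelberger and Swan \cite[Theorem 1]{Swan} says that $\mu(g)=(-1)^{\deg g}$ exactly when the discriminant $\Delta$ of $G$ is a square in $\mathcal O$. As $\sqrt\Delta$ lies in an unramified extension, this happens exactly when the Hilbert symbol $(\Delta,2)$ is $1$. This symbol equals $\chi(\mathrm N_{\mathcal O/\Z_2}\Delta)$, where
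\[
\chi(u)=(-1)^{(u^2-1)/8}=(-1)^{(\log u)/4}\qquad(u\in\Z_2^\times).
\]
Since $\chi(-1)=1$, we get $\mu(g)=(-1)^{\deg f}\chi(\mathrm NG')$.

In $\mathcal R$ we have $G'A\equiv W^2(1+2X)\pmod 8$. Moreover $\mathrm NA$ is independent of $s$, because $G$ and $F$ have the same resultant with $A$. So, up to a sign independent of $s$, $\mu(g)$ equals $\chi(\mathrm N(1+2X))$.

Let $\tau$ be the automorphism of $\mathcal R$ lifting the squaring map, and put $\partial z=(\tau z-z^2)/2$. We have $\Tr\tau X=\Tr X$ and $\log(1+2X)\equiv2X-2X^2-4X^4\pmod8$. Therefore
\begin{equation}\label{eq:log}
\tfrac14\log\mathrm N(1+2X)\equiv\Tr(X+\partial X)\pmod2 .
\end{equation}
For $Y\in\mathcal O[T,1/(AW)]$ define the rational function
\[
\partial_0Y=\tfrac12\left(Y^\tau(T^2)-Y(T)^2\right),
\]
where $Y^\tau$ is obtained by applying $\tau$ to the coefficients. It does not depend on $s$. From $\tau T=T^2+2\partial T$ and Taylor's formula,
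\[
\partial Y\equiv\partial_0Y+Y'^2\,\partial T\pmod{2\mathcal R}.
\]
In $\mathcal R$ we have $\Psi=-S^8$, so $\partial\Psi\equiv\Psi^2\pmod2$. Taking $Y=\Psi$ thus determines $\partial T$ modulo $2$. Taking $Y=X$, we find that $X+\partial X$ reduces to the class modulo $g$ of
\[
R=x+\overline{\partial_0X}+\frac{x'^2}{\rho'^2}\left(\rho^2+\overline{\partial_0\Psi}\right),
\]
where a bar denotes reduction modulo $2$.

If $Y=Y_1/Y_2$ with $\deg Y_i\le k$, then $\overline{Y_2}^{\,4}\,\overline{\partial_0Y}$ is a polynomial of degree at most $4k$. Together with $x'/\rho'=(w^2x)'a^2/w^4$, this proves (a). The congruence $(\partial_0Y)'\equiv TY'^2+YY'\pmod 2$ gives the second formula in (b).

By \eqref{eq:log}, $\mu(g)/\mu(f)=(-1)^\Phi$, where $\Phi$ is the trace to $\F_2$ of
\[
\sum_{g(\xi)=0}R(\xi)-\sum_{f(\xi)=0}R(\xi).
\]
Now (c) follows from the residue theorem for $R\,(g'/g-f'/f)\,dT=Rw^2s^8\,dT/(fg)$.
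\end{proof}

\subsection{Analysis on short exponential sums}

\begin{lem}\label{lem:coker}
Let $N>D\ge2$, let $\cE_1=\kk[x_i:i\in\Z/N\Z]/(x_i^2)$, and let
\[
P=\sum_ic_ix_ix_{i+1}\cdots x_{i+D-1}
\]
with all $c_i\ne0$. Then
\[
\dim\cE_1/(P)\le2^{N-1}\left(1+(1-2^{1-D})^{\lfloor N/(D+1)\rfloor}\right).
\]
\end{lem}
\begin{proof}
Choose $u=\lfloor N/(D+1)\rfloor$ intervals of length $D$ in $\Z/N\Z$, disjoint and pairwise nonadjacent. Let $\cE_1'$ be the quotient of $\cE_1$ by the variables outside these intervals. The module $\cE_1$ has a filtration with $2^{N-Du}$ quotients isomorphic to $\cE_1'$. Hence $\dim\cE_1/(P)\le2^{N-Du}\dim\cE_1'/(P)$.

In $\cE_1'$ only the $u$ terms of $P$ belonging to the chosen intervals survive. So $\cE_1'$, with multiplication by $P$ as differential, is a tensor product of $u$ spaces of dimension $2^D$, each with a differential of rank one. By the K\"unneth formula its homology has dimension $(2^D-2)^u$. The cokernel of $P$ therefore has dimension $\frac12(2^{Du}+(2^D-2)^u)$.
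\end{proof}

The next proposition takes the place of the cohomological estimates used for large $q$.

\begin{prop}\label{prop:rank}
Given $\epsilon>0$ and an integer $d\ge1$, there are integers $j,D\ge2$, depending only on $q,\epsilon,d$, with the following property. Let $0<\eta\le\epsilon/(4\log_2q)$, and let $\Pi$ be a prime of degree $\lfloor\eta n\rfloor$. Let $L$ be squarefree of degree at most $n$, coprime to $\Pi$, with no prime factor of degree less than $j$. For an integer $t\ge\epsilon n$ and any $v_0\in\F_q[T]$ put
\[
\mathcal A=\{v:\deg v<t\},\qquad \mathcal A^*=\{v\in\mathcal A:(v+v_0,L)=1\}.
\]
Suppose that $\Phi:\mathcal A^*\to\F_2$ has the form
\begin{equation}\label{eq:shape}
\Phi(v)=\sum_{\iota\in H(\Pi)}c_\iota\,\iota(v)^{2^D-1}+P_0(v)+\sum_{\iota\in H(L)}\frac{P_\iota(v)}{\iota(v+v_0)},
\end{equation}
where $c_\iota\in\kk^\times$, $P_0$ has degree less than $D$, and each $P_\iota$ has degree at most $d$. Then
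\[
\sum_{v\in\mathcal A^*}(-1)^{\Phi(v)}\ll q^{t-\delta n},
\]
where $\delta>0$ and the implied constant depend only on $q,\epsilon,d,\eta$.
\end{prop}
\begin{proof}
Choose $j\ge2$ with $(4j)^{(\log_2q)/j}\le2^{\epsilon/4}$, and put $D=4j+d+1$. Write $N=\log_2|\Pi|$ and $J=\log_2|L|$. Then
\begin{equation}\label{eq:sizes}
N\le\epsilon n/4,\qquad(4j)^{J/j}\le2^{\epsilon n/4}.
\end{equation}
Inclusion and exclusion give $|\mathcal A^*|=q^t\phi(L)/|L|+O(q^{o(n)})$. It is thus enough to show that each of the two level sets $Z$ of $\Phi$ satisfies
\begin{equation}\label{eq:goal}
|Z|\le\frac{q^t}2\cdot\frac{\phi(L)}{|L|}+O(q^{t-\delta n}).
\end{equation}
We do so by bounding the dimension of the space $\kk^Z$ of functions on $Z$.

\emph{Step 1: a filtration.} For each $\varpi\mid L$, the functions $\iota(v+v_0)$ with $\iota\in H(\varpi)$ form a cycle under squaring, of length at least $j$. Cut each cycle into consecutive blocks whose lengths lie in $[j,2j)$. There are at most $J/j$ blocks in all. For a block $r$, let $j_r$ be its length, $Y_r$ its first function, and $r+1$ the next block in the same cycle. The block consists of the functions $Y_r^{2^l}$ with $0\le l<j_r$. With $Q_r=2^{j_r}$ we have
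\begin{equation}\label{eq:next}
Y_{r+1}=Y_r^{Q_r}.
\end{equation}
None of these functions vanishes on $Z$. Let $\gamma=1/(J+2)$. For a set $B$ of blocks put
\[
\omega_B=\prod_{r\in B}Y_r^{-1},\qquad \operatorname{wt}(B)=\sum_{r\in B}(j_r-1-\gamma).
\]
For real $\lambda$, let $\cF_\lambda\subset\kk^Z$ be spanned by the functions $\omega_B\,p$, where $p$ has degree at most $\lambda-\operatorname{wt}(B)$. This filtration is increasing and exhaustive, and it is zero for $\lambda<0$.

We claim that $Y_r^{-1}\cF_\lambda\subset\cF_{\lambda+2j}$. Given $B$, take $l\ge0$ maximal such that $r,\ldots,r+l-1$ are distinct members of $B$. Repeated use of $Y_r^{-2}=Y_r^{Q_r-2}Y_{r+1}^{-1}$ gives
\[
Y_r^{-1}\omega_B=\omega_{B'}\prod_{0\le i<l}Y_{r+i}^{Q_{r+i}-2},\qquad B'=(B\setminus\{r,\ldots,r+l-1\})\cup\{r+l\}.
\]
This is valid also when $B$ contains the whole cycle. Since $Y_r^{Q_r-2}$ has degree at most $j_r-1$, the total weight goes up by at most $l\gamma+j_{r+l}-1\le2j$. This proves the claim.

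Now $Y_r^{-2^l}=Y_r^{Q_r-2^l}Y_{r+1}^{-1}$. Hence multiplication by any term $P_\iota(v)/\iota(v+v_0)$ of \eqref{eq:shape} maps $\cF_\lambda$ into $\cF_{\lambda+4j+d}=\cF_{\lambda+D-1}$.

\emph{Step 2: relations in the graded space.} The space $\mathcal G=\bigoplus_\lambda\cF_\lambda/\cF_{<\lambda}$ has dimension $|Z|$. Linear functions act on it as commuting operators of degree one. These operators have square zero, because the square of a linear function is linear. So $\mathcal G$ is a module over
\[
\cE=\operatorname{Sym}(\mathcal A^\vee)/(y^2:y\in\mathcal A^\vee),\qquad\mathcal A^\vee=\operatorname{Hom}_{\F_2}(\mathcal A,\kk),
\]
an algebra of dimension $q^t$. The module is generated by the classes $[\omega_B]$, taken in degree $\operatorname{wt}(B)$.

Let $y_{r,l}\in\mathcal A^\vee$ be the linear part of $Y_r^{2^l}$. List $H(\Pi)$ as $x_i$, $i\in\Z/N\Z$, in the cyclic order given by squaring. The first sum in \eqref{eq:shape} is then a form $P$ as in Lemma \ref{lem:coker}. The class $[\omega_B]$ is annihilated by each of the following elements.
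\begin{enumerate}
\item[(R1)] $y_{r,l}$, for $r\in B$ and $0\le l<j_r$. Indeed $Y_r^{2^l}Y_r^{-1}=Y_r^{2^l-1}$ has degree at most $l<j_r-\gamma$.
\item[(R2)] $y_{r,0}\cdots y_{r,j_r-1}$, for $r\notin B$. Indeed $Y_r^{Q_r-1}=Y_{r+1}Y_r^{-1}$ has weight at most $j_r-\gamma<j_r$.
\item[(R3)] $\prod_ry_{r,1}\cdots y_{r,j_r-1}$, the product being over the blocks of a cycle that does not meet $B$. Indeed $\prod_rY_r^{Q_r-2}=\prod_rY_r^{-1}$ by \eqref{eq:next}, and the right side has smaller weight.
\item[(R4)] $P$. Indeed $\Phi$ is constant on $Z$, so $P\omega_B\in\cF_{\operatorname{wt}(B)+D-1}$ by Step 1.
\end{enumerate}

\emph{Step 3: counting.} Let $\cE_0=\kk[y_{r,l}]/(y_{r,l}^2)$, where the $y_{r,l}$ are now $J$ independent variables. Let $I_B\subset\cE_0$ be the ideal generated by (R1)--(R3), and let $\cE_1$ be as in Lemma \ref{lem:coker}. There is a natural map $\cE_0\otimes\cE_1\to\cE$, and Step 2 shows that
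\begin{equation}\label{eq:tensor}
|Z|\le\sum_B\dim\Bigl(\cE\otimes_{\cE_0\otimes\cE_1}\bigl(\cE_0/I_B\otimes\cE_1/(P)\bigr)\Bigr).
\end{equation}
The ideal $I_B$ is generated by monomials. A block contributes one monomial to the quotient if it is in $B$, and $Q_r-1$ otherwise. Relation (R3) removes one further monomial from each cycle that does not meet $B$. Therefore
\begin{equation}\label{eq:exact}
\sum_B\dim\cE_0/I_B=\prod_{\varpi\mid L}(|\varpi|-1)=\phi(L).
\end{equation}

Call a quotient of $\cE_0$ by $k$ of its variables a \emph{cell} of codimension $k$. It has dimension $2^{J-k}$. We claim that the modules $\cE_0/I_B$ have filtrations whose quotients are cells, with at most $(4j)^{J/j}$ cells for all $B$ together.

Consider the algebra $\kk[y_0,\ldots,y_{i-1}]/(y_0^2,\ldots,y_{i-1}^2,y_0\cdots y_{i-1})$. It is filtered by the ideals $(y_0\cdots y_{l-1})$. There are $i$ successive quotients, and the $l$-th is obtained by setting $y_0=\cdots=y_l=0$. Apply this to each block outside $B$. If (R3) is ignored, a cycle then gives $\prod_r(j_r+1)$ cells as $B$ varies over the sets of its blocks. Modulo (R2), the monomial (R3) is annihilated by every variable of its cycle. Dividing by it changes only the cell obtained by setting all $y_{r,0}=0$, and removes the top monomial of that cell. The same filtration cuts what is left into at most $\sum_rj_r$ cells. So a cycle gives at most $2\prod_r(j_r+1)\le\prod_r(4j)$ cells. Taking tensor products over the cycles proves the claim.

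By Lemma \ref{lem:indep}, any $k$ of the $y_{r,l}$, together with all the $x_i$, span a subspace of $\mathcal A^\vee$ of dimension at least $\min(k+N,t)$. The quotient of $\cE$ by these elements thus has dimension at most
\[
q^t\left(2^{-k-N}+2^{-t}\right).
\]
In \eqref{eq:tensor}, filter $\cE_0/I_B$ by cells and $\cE_1/(P)$ by a composition series, whose factors are annihilated by all $x_i$. By \eqref{eq:exact}, the sum of $2^{-k}$ over all cells is $\phi(L)/|L|$. The tensor product is right exact, so
\[
|Z|\le q^t\,\dim\bigl(\cE_1/(P)\bigr)\left(2^{-N}\frac{\phi(L)}{|L|}+2^{-t}(4j)^{J/j}\right).
\]
Lemma \ref{lem:coker} and \eqref{eq:sizes} now give \eqref{eq:goal}, since $N\gg\eta n$.
\end{proof}

\section{Proof of Theorem \ref{thm:mu}}

Let $\kappa\ge1$. We say that $\rho\in\F_q(T)$ is \emph{$\kappa$-adapted} to a prime $\Pi$ if $\rho$ and $\rho^{[2]}$ are units at $\Pi$ and $\rho'$ vanishes to order exactly $2\kappa$ at $\Pi$. This depends only on $\rho$ modulo $\Pi^{2\kappa+2}$. It is preserved on adding $s^8$ with $\Pi\mid s$. An example is $\rho=1+\Pi^2+\Pi^{2\kappa+1}$.

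\begin{prop}\label{prop:line}
Given $\epsilon>0$, there is $\kappa=\kappa(q,\epsilon)$ with the following property. Let $0<\eta\le\epsilon/(8\log_2q)$, and let $\Pi$ be a prime of degree $\lfloor\eta n\rfloor$. Let $f$ be monic, let $\Pi\nmid fa$, and suppose that $f/a$ is $\kappa$-adapted to $\Pi$. If $u\ge\epsilon n$ is an integer and $\deg a+9u\le\deg f\le n$, then
\[
\sum_{\deg s<u,\ \Pi\mid s}\mu(f+as^8)\ll\frac{q^{u-\delta n}}{|\Pi|},
\]
where $\delta>0$ and the implied constant depend only on $q,\epsilon,\eta$.
\end{prop}
\begin{proof}
Fix a power of two $E\ge8/\epsilon$, and put $d=1+\log_2(8E)$. Take $j,D$ from Proposition \ref{prop:rank} for the parameters $\epsilon/2$ and $d$. Put
\[
e_0=2^D-1,\qquad\kappa=2e_0+1.
\]
Let $c=(f,a)$, and divide $f$ and $a$ by $c$. This does not change $\rho=f/a$. In the notation \eqref{eq:w}, it suffices to bound the sum of $\mu(g)$ over those $s$ with $(g,cw)=1$. Note that $w\ne0$ and $\deg(cw)\le n$.

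Let $M$ be the product of $\varpi^{\lceil\nu/E\rceil}$ over the prime powers $\varpi^\nu\,\|\,cw$ such that $\varpi\ne\Pi$ and either $\nu>E$ or $\deg\varpi<j$. Then $\deg M\le2n/E+O(1)$, and so
\[
t:=u-\deg(\Pi M)\ge\epsilon n/2.
\]
Split the sum into classes of $s$ modulo $\Pi M$. In a class that contributes at all, replace $f$ by one of the contributing polynomials $g$. This changes neither $w$ nor the hypotheses. We may thus assume that $(f,cw)=1$ and that $s=\Pi Mv$ with $\deg v<t$.

Let $L$ be the product of the primes dividing $cw$ but not $\Pi Ma$. Squaring is bijective modulo $L$, so there is $v_0$ with
\begin{equation}\label{eq:modL}
g\equiv a(\Pi M)^8(v+v_0)^8\pmod L .
\end{equation}
Modulo any other prime factor of $cw$ we have $g\equiv f$. So the condition $(g,cw)=1$ becomes $(v+v_0,L)=1$.

It remains to check that the function $\Phi$ of Lemma \ref{lem:formula} has the form \eqref{eq:shape}. At $\infty$ and at the roots of $\Pi M$ we use the expansion
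\begin{equation}\label{eq:expand}
\frac{Rw^2s^8}{fg}=\sum_{e\ge1}\frac{Rw^2a^{e-1}s^{8e}}{f^{e+1}}=\sum_{e\ge1}\frac{R\rho's^{8e}}{\rho^{e+1}}.
\end{equation}

\emph{The point $\infty$ and the roots of $M$.} At $\infty$ we have $|R|\le q^{8n}$, $|\rho'/\rho|\le q^{-1}$ and $|s^8/\rho|\le q^{-\epsilon n}$. Only terms with $e\le8/\epsilon\le E$ can have a residue there. At a root of $M$ of multiplicity $\nu$ in $cw$, the function $Rw^2$ has a pole of order at most $6\nu$, while $s$ vanishes to order at least $\nu/E$. Again only $e\le E$ contributes. By \eqref{eq:binary}, all these residues have degree at most $d<D$ in $v$.

\emph{The roots $\theta$ of $w$ that are not roots of $\Pi M$.} Here $Rw^2$ has a pole of order at most $6E$, and $g^{8E}\equiv g(\theta)^{8E}$ modulo $(T-\theta)^{8E}$. The residue therefore equals
\[
g(\theta)^{-8E}\Res_\theta\frac{Rw^2s^8g^{8E-1}}{f}\,dT .
\]
The last residue has degree at most $d$ in $v$, since $s^8g^{8E-1}$ is a product of $d$ factors that are $\F_2$-affine in $v$. If $a(\theta)=0$, then $g(\theta)$ is constant. Otherwise $\theta$ is a root of $L$, and by \eqref{eq:modL}, $g(\theta)^{8E}$ is a nonzero constant times $\iota(v+v_0)$ for some $\iota\in H(L)$.

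\emph{The roots $\theta$ of $\Pi$.} Put $z=T-\theta$. The orders at $\theta$ of $w$ and $\rho'$ are $\kappa$ and $2\kappa$. By Lemma \ref{lem:formula}, $R$ has order at least $-8\kappa$, $x$ has order at least $-2\kappa$, and $x'$ has order exactly $-2\kappa$.

The $e$-th term of \eqref{eq:expand} can have a residue only if $8e<6\kappa$, which implies $e<3\cdot2^{D-1}$. In this range only $e_0$ and $e_0+2^{D-1}$ have binary digit sum at least $D$. By \eqref{eq:binary}, the other terms have degree less than $D$.

The two remaining values of $e$ are odd, so $\rho's^{8e}\rho^{-e-1}$ is a square. The residue of a Laurent series is the coefficient of $z^{-2}$ in its derivative. By Lemma \ref{lem:formula}(b), the derivative of the $e$-th term is
\[
\frac{R'\rho's^{8e}}{\rho^{e+1}}=(x'+xx')\frac{\rho's^{8e}}{\rho^{e+1}}+\frac{x'^2s^{8e}}{\rho^e}.
\]
The first summand has order at least $8e-2\kappa\ge0$. The second has order at least $8e-4\kappa=8(e-e_0)-4$. So only $e=e_0$ contributes, through
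\[
\rho\cdot\left(x'^2s^{8e_0}\rho^{-2^D}\right).
\]
Since $x'$ is a square, the expression in parentheses is a fourth power. It is thus a Laurent series in $z^4$, of order at least $-4$. Its $z^{-4}$-coefficient is a nonzero constant times $v(\theta)^{8e_0}$. The $z^2$-coefficient of $\rho$ is $\rho^{[2]}(\theta)\ne0$. Hence the residue at $\theta$ is
\[
c_\theta\,v(\theta)^{8e_0}+(\text{a function of degree less than }D),\qquad c_\theta\ne0.
\]

Finally, apply $\Tr_{\F_q/\F_2}$ term by term, as the sum of the $2^i$-th powers for $0\le i<\log_2q$. This does not raise degrees. As $i$ and the root $\theta$ of $\Pi$ vary, the maps $v\mapsto v(\theta)^{8\cdot2^i}$ run exactly once over $H(\Pi)$. So $\Phi$ has the form \eqref{eq:shape}. By Proposition \ref{prop:rank}, each of the $|M|$ classes contributes $O(q^{t-\delta n})$.
\end{proof}

We now prove Theorem \ref{thm:mu}. Let $\sS$ be the set of polynomials in the sum. As $a_1a_2$ is not a square, $|\sS|=q^{2h}$ and $(a_1a_2)'\ne0$. Take $\kappa$ from Proposition \ref{prop:line} for the parameter $\epsilon/10$, and fix an admissible $\eta$ with $(\kappa+1)\eta\le\epsilon/4$. Choose a prime $\Pi\nmid(a_1a_2)'$ of degree $\lfloor\eta n\rfloor$.

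The ring $\F_q[T]$ is free over $\F_q[T^2]$ with basis $1,T$, and in this basis the pair $a_1,a_2$ has determinant $(a_1a_2)'$. So every class $\alpha$ modulo $\Pi^{2\kappa+2}$ contains a polynomial
\[
a_\alpha=a_1l_1^2+a_2l_2^2,\qquad\deg l_i<(\kappa+1)\deg\Pi\le h/4 .
\]
In particular, the proportion of members of $\sS$ divisible by $\Pi$ is $1/|\Pi|$, and these may be ignored.

Let $\Gamma$ be the nonempty set of $\kappa$-adapted classes modulo $\Pi^{2\kappa+2}$. For an invertible class $\alpha$ put $\sS_\alpha=\{f\in\sS:f/\alpha\in\Gamma\}$. Let $u=\lfloor h/8\rfloor$. Then $\sS_\alpha$ is a disjoint union of sets
\[
\{f+a_\alpha s^8:\deg s<u,\ \Pi\mid s\},
\]
and $\deg a_\alpha+9u\le\deg a_0$. By Proposition \ref{prop:line}, the sum of $\mu$ over $\sS_\alpha$ is $O(q^{-\delta n}|\sS_\alpha|)$. Each $f\in\sS$ coprime to $\Pi$ lies in exactly $|\Gamma|$ of the sets $\sS_\alpha$. Summing over $\alpha$ and dividing by $|\Gamma|$ completes the proof. \qed

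\section{Proof of Theorem \ref{thm:gap} and Corollary \ref{cor:alpha}}

Let $\sigma=\lfloor\epsilon n/(4K)\rfloor$. For $0\le i\le2\sigma$ define the $\F_q$-vector space
\[
V_i=\Bigl\{\sum_{k=1}^Ka_kx_k^2:\deg x_k<h_k-i\Bigr\}.
\]
Then $\sS=a_0+V_0$ and $\dim V_{2\sigma}\ge\dim V_0-2K\sigma\ge n/2$. Let $V_\infty$ be the $\F_q[T^2]$-module generated by $a_1,\ldots,a_K$. It has rank two, since otherwise the nonzero members of $V_0$ would all have degrees of the same parity, giving $\dim V_0\le(n+1)/2$.

Let $d_i(b)$ be the codimension of the image of $V_i$ in $\F_q[T]/(b)$. The set $\sS$ contains at most $q^{d_0(b)}|\sS|/|b|$ multiples of $b$. Call $b$ \emph{regular} if $V_\sigma$ and $V_\infty$ have the same image modulo $b$.

\begin{lem}\label{lem:irregular}
We have
\[
\sum_{\substack{\deg b\le n/2\\ b\text{ not regular}}}\frac{q^{d_0(b)}}{|b|}\ll q^{-\sigma/2}.
\]
\end{lem}
\begin{proof}
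Suppose that $V_{i+1}$ and $V_i$ have the same image modulo $b$, where $\sigma\le i<2\sigma$. Since $T^2V_{i+1}\subset V_i$, this image is stable under multiplication by $T^2$. It contains every $a_k$, so $b$ is regular. Hence $d_0(b)\le d_\sigma(b)\le d_{2\sigma}(b)-\sigma$ whenever $b$ is not regular.

On the other hand, $q^{d_{2\sigma}(b)}/|b|$ is the proportion of members of $V_{2\sigma}$ divisible by $b$. Sum this over all $b$ of degree at most $n/2$. The zero polynomial contributes $O(1)$, and the other members contribute $q^{o(n)}$ by the divisor bound.
\end{proof}

Sum \eqref{eq:Lambda} over $f\in\sS$, and consider first the terms with $m$ squarefree and $\deg m\le n/2$. If $(m,g)\ne1$, then $m$ divides no member of $\sS$. If $(m,g)=1$, then $V_\infty$ maps onto $\F_q[T]/(m)$, because every class modulo $m$ is a square. If moreover $m$ is regular, it divides exactly $|\sS|/|m|$ members of $\sS$. By Lemmas \ref{lem:mainterm} and \ref{lem:irregular}, these terms contribute
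\[
|\sS|\left(\frac{|g|}{\phi(g)}+O(q^{-\delta n})\right).
\]

In the remaining terms $\deg b<n/2$, and by Lemma \ref{lem:irregular} we may assume that $b$ is regular. For each $k$, the polynomial $a_kT^{2(h_k-\sigma)}$ is then congruent modulo $b$ to a member of $V_\sigma$. The difference is a multiple of $b$ of the form
\[
v_k=\sum_la_lx_{kl}^2,\qquad\deg x_{kl}\le h_l-\sigma,
\]
with equality exactly when $l=k$. Comparing degrees shows that $\det(x_{kl})\ne0$. Since $V_\infty$ has rank two, two of the $v_k$, say $v_1$ and $v_2$, are linearly independent over $\F_q(T^2)$.

We have $v_kx^2\in V_0$ whenever $\deg x<\sigma$. So $\{m:mb\in\sS\}$ is a disjoint union of sets
\[
\{m+(v_1/b)x_1^2+(v_2/b)x_2^2:\deg x_1,\deg x_2<\sigma\}.
\]
Theorem \ref{thm:mu} applies to each of these and saves a factor $q^{\delta n}$. The number of pairs $(m,b)$ with $mb\in\sS$ is at most $q^{o(n)}|\sS|$, so the remaining terms contribute $O(q^{-\delta n}|\sS|)$. There are only $O(nq^{n/2})$ proper prime powers of degree $n$, and Theorem \ref{thm:gap} follows. \qed

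\medskip

To prove Corollary \ref{cor:alpha}, let $g_1,g_2$ be the denominators of consecutive convergents to $\alpha$, with $\nu=\deg g_2>\deg g_1$ large. They are coprime, and $\|\alpha g_i\|\le q^{-\nu}$. Fix a small $\eta>0$, choose an even integer $h=(1/3+\eta)\nu+O(1)$, and put $n=\nu+h$.

Since $\alpha$ is within $q^{-2\nu}$ of a reduced fraction with denominator $g_2$, there is $c$ of degree less than $\nu$ with $\|\alpha(T^n+c)+\beta\|\le q^{-\nu}$. The $q^{2h}$ distinct polynomials
\[
f=T^n+c+g_1x+g_2y,\qquad\deg x,\deg y<h,
\]
all satisfy $\|\alpha f+\beta\|\le q^{h-\nu}$. The ratio $2h/n$ tends to a limit greater than $1/2$. So Theorem \ref{thm:gap}, applied with $(a_1,\ldots,a_4)=(g_1,Tg_1,g_2,Tg_2)$, shows that one of them is irreducible. Finally, $(\nu-h)/n$ tends to $(2-3\eta)/(4+3\eta)$, which exceeds $1/2-\epsilon$ for small $\eta$. \qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

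By summing over the constant term and decreasing $\epsilon$ slightly, we may assume that $0\in\mathcal I$ and $c_0\ne0$.

In case (ii), the free positions form at most $2K+3$ disjoint progressions of difference $2$. Add to $\mathcal I$ those with fewer than $\epsilon n/(4K+6)$ terms, and sum over the values of the corresponding coefficients. At least $(1/2+\epsilon/2)n$ positions remain free. Theorem \ref{thm:gap} now applies, with each $a_i$ ($i\ge1$) a positive power of $T$. Since $|g|/\phi(g)=q/(q-1)$, this proves (ii).

In case (i) put $r=k+\ell$ and $h=n-r$, and write $[i,i')$ for the span of the monomials $T^e$ with $i\le e<i'$. Thus $\sS$ is a coset of $[k,n-\ell)$. Sum \eqref{eq:Lambda} over $\sS$. Only $m$ coprime to $T$ occur, and each such $m$ of degree at most $h$ divides exactly $q^h/|m|$ members of $\sS$. By Lemma \ref{lem:mainterm}, these $m$ contribute $q^h(q/(q-1)+O(q^{-n/7}))$.

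Now fix $\nu$ with $h<\nu\le n$, and let
\[
\mathcal H=\{(m,b):\deg m=\nu,\ mb\in\sS\}.
\]
We partition $\mathcal H$ into lines. Let $\sigma=2\lfloor\epsilon n/4\rfloor$, $k_1=\lceil k/2\rceil$ and $\ell_1=\lceil\ell/2\rceil$, and put
\[
U=[k_1,\nu-\ell_1-\sigma)\times[k_1,n-\nu-\ell_1-\sigma),\qquad V=[k,n-\ell-\sigma).
\]
For $(m,b)\in\mathcal H$ define the space of tangent directions
\[
\mathcal D(m,b)=\{(a,c)\in U:ab+cm\in V\}.
\]
We have $\dim U\ge n-r-2\sigma-2$. For $(a,c)\in U$, the polynomial $ab+cm$ lies in $[k_1,n-\ell_1-\sigma)$, which contains $V$ with codimension at most $r/2$. Hence
\[
\dim\mathcal D(m,b)\ge n-\tfrac32r-2\sigma-2>0 .
\]
This inequality is the source of the constant $2/3$.

A nonzero $(a,c)\in\mathcal D(m,b)$ has $a\ne0$. Indeed, otherwise $cm$ would be a nonzero member of $V$ divisible by $T^km$, which is impossible because $k+\nu>n-\ell$.

Let $(a,c)\in\mathcal D(m,b)$ and $\deg s<\sigma$. Then $m+as$ and $b+cs$ are monic of degrees $\nu$ and $n-\nu$, and
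\[
(m+as)(b+cs)=mb+(ab+cm)s+acs^2\in\sS,
\]
because $ac\in[k,n-\ell-2\sigma)$. In the same way $(\tilde ac+\tilde ca)s\in V$ for every $(\tilde a,\tilde c)\in U$, and so
\[
\mathcal D(m+as,b+cs)=\mathcal D(m,b).
\]
Choose one nonzero vector $(a,c)$ in each space that occurs as some $\mathcal D(m,b)$. The corresponding lines $\{(m+as,b+cs):\deg s<\sigma\}$ partition $\mathcal H$.

On each line, write $s=x_1^2+Tx_2^2$ and apply Theorem \ref{thm:mu} with $(a_0,a_1,a_2)=(m,a,Ta)$. Since $|\mathcal H|\le q^{h+o(n)}$, we obtain
\[
\sum_{(m,b)\in\mathcal H}\mu(m)\ll q^{h-\delta n}.
\]
Summing over $\nu$ gives
\[
\sum_{f\in\sS}\Lambda(f)=q^h\left(\frac q{q-1}+O(q^{-\delta n})\right).
\]
Two squares in $\sS$ differ by a square in $[k,n-\ell)$, so $\sS$ contains at most $q^{h/2+1}$ squares. There are $O(nq^{n/3})$ higher powers of degree $n$. Both are negligible because $h\ge(1/3+\epsilon)n$, and (i) follows. \qed

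\medskip

The first two parts of Corollary \ref{cor:main} are the cases $k=0$ and $\ell=0$ of (i). For the third, let $h=\lceil(1/3+\epsilon)n\rceil$. There are $(1+o(1))2^h/n$ irreducible polynomials $T^n+v$ over $\F_2$ with $\deg v<h$. By Hoeffding's inequality, only an exponentially small proportion of all $v$ with $\deg v<h$ have more than $h/2+\epsilon n/4$ nonzero coefficients. So one of these irreducibles has at most $(1/6+\epsilon)n$ nonzero coefficients. \qed

\end{document}
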